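\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\h}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\,\mathrm d}
\renewcommand{\hat}{\widehat}

\title[Shifted prime power differences]{A power saving asymptotic to $k^{-3}$ for Furstenberg--S\'ark\"ozy patterns with shifted prime power differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

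\begin{document}

\begin{abstract}
Let $k\geq2$. We prove that a subset of $\{1,\dots,N\}$, and in particular a set of primes up to $N$, in which no two elements differ by $(p-1)^k$ with $p$ prime has size
\[
O_k(N^{1-\theta_k}),\qquad\text{where }\theta_k>0\text{ and }\theta_k=(1-o(1))k^{-3}\text{ as }k\to\infty .
\]
Only classical information on the zeros of Dirichlet $L$-functions is used.
\end{abstract}

\maketitle

\section{Introduction}

A set of integers of positive upper density contains two elements whose difference is a non-zero square. This answer to a question of Lov\'asz is due to Furstenberg \cite{Fur} and S\'ark\"ozy \cite{Sar}. S\'ark\"ozy's bound was improved by Pintz, Steiger and Szemer\'edi \cite{PSS}, Bloom and Maynard \cite{BM}, and Green and Sawhney \cite{GS}, among others. Recent preprints of OpenAI \cite{O1,O2} give a power saving for squares and for all intersective polynomials.

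S\'ark\"ozy also treated the differences $p-1$, where $p$ is prime. For these a power saving was found by Green, and Thorner and Zaman \cite{TZ} made it explicit. We write $[N]=\{1,\dots,N\}$.

\begin{theorema}[Green \cite{Gr}]
If $\A\subset[N]$ and $p-1\notin\A-\A$ for all primes $p$, then $|\A|\ll N^{1-c}$ for an absolute constant $c>0$.
\end{theorema}

Polynomials of higher degree at prime arguments were studied by Li and Pan \cite{LP}, Rice \cite{Rice}, and Doyle and Rice \cite{DR}. Wang considered the differences $(p-1)^k$ inside the set $\mathcal P_N$ of primes up to $N$.

\begin{theoremb}[Wang \cite{Wang}]
Let $k\geq1$. If $\A\subset\mathcal P_N$ and $(p-1)^k\notin\A-\A$ for all primes $p$, then
\[
|\A|/|\mathcal P_N|\ll(\log\log N)^{-1/(4k^3+23k^2)}.
\]
\end{theoremb}

For $k\geq2$ the strongest bound known to us is the case $h(x)=(x-1)^k$ of the following result.

\begin{theoremc}[OpenAI \cite{O3}]
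Let $h\in\Z[x]$ have degree $k\geq2$, positive leading coefficient, and a unit root to every modulus. There is $c_h>0$ such that $|\A|\ll_hN^{1-c_h}$ whenever $\A\subset[N]$ has no non-zero difference $h(p)$ with $p$ prime.
\end{theoremc}

The exponent is not specified. The proof measures density by a multilinear form in more than $(2^k)!$ variables, and in the parallel argument of \cite{O2} the exponent is smaller than the reciprocal of the number of variables (see \cite[Section 1]{FLMMR}). Theorem C also rests on a companion preprint, according to which no Dirichlet $L$-function vanishes in $\Re s>7/8$. For the differences in Theorem B we obtain an exponent asymptotic to $k^{-3}$, and we do not need a zero-free half-plane.

\begin{theorem}\label{main}
There are numbers $\theta_k>0$ $(k\geq2)$, with $k^3\theta_k\to1$ as $k\to\infty$, for which the following holds. If $\A\subset[N]$ and $(p-1)^k\notin\A-\A$ for all primes $p$, then
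\[
|\A|\ll_kN^{1-\theta_k}.
\]
In particular $\theta_k\geq c/k^3$ for an absolute constant $c>0$, and if $\A\subset\mathcal P_N$ then
\[
|\A|/|\mathcal P_N|\ll_kN^{-\theta_k}\log N.
\]
\end{theorem}

The implied constant is ineffective, because we use Siegel's theorem. We add nothing to Theorem A when $k=1$.

The greedy algorithm produces such sets of primes of size $\gg N^{1-1/k}$, so the exponent cannot exceed $1/k$. We have not closed this gap, and there is a Diophantine obstacle to narrowing it. Applying a bound $N^{1-\theta}$ to the set of $x$ for which $\alpha x$ lies in a short arc modulo one gives
\[
\min_{p\leq P}\|\alpha(p-1)^k\|\ll P^{-k\theta}\qquad\text{uniformly in }\alpha\in\mathbb R .
\]
Theorem \ref{main} thus yields the exponent $(1-o(1))k^{-2}$ in this problem. The exponents known to us for small fractional parts of polynomials at primes are also of order $k^{-2}$ \cite{Baker,Hu}. A saving of larger order than $k^{-3}$ would therefore already be new for these very special sets.

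Our arithmetic input is a complex weight on the primes whose exponential sums have major-arc asymptotics with a power saving. Fix a smooth function $\psi$, supported in $[1/4,2]$ and equal to $1$ on $[1/3,1]$. Let $m_d$ be the product over all primes $p$ of the uniform probability measures on $\{y\in\Z_p:dy+1\in\Z_p^\times\}$. Given $P$, define the height of $\alpha$ by
\[
\h(\alpha)=\min_{q\geq1}\bigl(q+P^k\|q\alpha\|\bigr).
\]

\begin{theorem}\label{thm2}
For each $k\geq2$ there are $\eta,\sigma\in(0,10^{-3})$ with the following property. Let $P$ be large and $1\leq d,R\leq P^\eta$. There is a finitely supported function $\varpi$ on $\{y\geq1:dy+1\text{ is prime}\}$ such that, for every $1$-bounded function $w$ of period $s\leq R$, the sum
\[
S_w(\alpha)=\sum_y\varpi(y)w(y)e(\alpha y^k)
\]
satisfies the following estimates.
\begin{enumerate}
\item If $q\leq R$ and $|\beta|\leq RP^{-k}$, then
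\[
S_w(a/q+\beta)=\hat\psi(P^k\beta)\int w(y)e(ay^k/q)\rd m_d(y)+O(P^\eps/R).
\]
\item For all $\alpha$ we have $S_w(\alpha)\ll sP^\eps\bigl(\h(\alpha)^{-1/(2k)}+P^{-\sigma}\bigr)$.
\end{enumerate}
Moreover, any sufficiently small fixed $\eta$ is permissible once $k\geq k_0(\eta)$, with $\sigma=(1-300\eta)k^{-2}$.
\end{theorem}

\subsection*{Outline of the argument}

We use the framework of \cite{O1,O2,O3}. A set is replaced by the function built from its Fourier coefficients at rationals of small denominator. This function is measured by a seminorm coming from a reflection positive measure, and the seminorm takes the place of the density in an increment argument. Our measures at large primes, including the majority rule which defines them, are a variant of the measures in those papers. We prove everything that we need from this framework. Three further ingredients lead to Theorem \ref{main}.

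First, those measures are available only for primes exceeding a large power of $k$. Conditioning on all smaller primes at every step is too expensive. We construct other measures at these primes, so that one conditions only on a sparse random set of them. This is done in Section 5.

Secondly, the restriction estimate of Section 4 makes all truncation errors small relative to the seminorm. We can then truncate at an arbitrarily small power of $N$. As a result the number of variables in the seminorm does not affect the exponent for large $k$, and we retain the whole minor-arc saving $N^{-\sigma/k}$.

Thirdly, we correct the von Mangoldt weight by a combination of characters, an idea related to the damping term in \cite{Gr}. In Section 3 we choose the coefficients by solving a linear system, which makes the weight exactly equidistributed to small moduli.

Section 6 contains the increment argument, and Appendix A the Type I and Type II estimates.

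\section{Notations and Preliminaries}

\subsection{Notations}

We write $e(x)=e^{2\pi ix}$, $\T=\mathbb R/\Z$ and $\hat\Z=\prod_p\Z_p$. Compact groups carry Haar probability measure, and $\hat F(\alpha)=\int F(t)e(\alpha t)\rd t$. The characters of $\hat\Z$ are indexed by rationals modulo one. The von Mangoldt and Euler functions are $\Lambda$ and $\phi$, and $c_q$ is the Ramanujan sum. Statements involving $\eps$ hold for every $\eps>0$. Outside Section 5, implied constants may depend on $k$, $\eps$ and the other fixed parameters.

\subsection{Preliminaries}

The first lemma combines the classical zero-free region, Siegel's theorem and Bombieri's density estimate \cite[Th\'eor\`eme 14]{Bom}; see also \cite{TZ}.

\begin{lemma}[Zeros]\label{zeros}
There are absolute constants $0<c_1\leq1\leq c_2$ such that, for $T\geq2$, the $L$-functions of primitive characters of conductor at most $T$ have between them at most one zero with $\Re s\geq1-c_1/\log T$ and $|\Im s|\leq T$. If this zero $\beta_1$ exists, it is real and simple, and we put $\nu=(1-\beta_1)\log T$. Otherwise put $\nu=1$. Then $\nu\gg T^{-\eps}$. For $0\leq x\leq1$, the number of other non-trivial zeros with $\Re s\geq1-x$ and $|\Im s|\leq T$ is $O(\nu T^{c_2x})$.
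\end{lemma}

\begin{lemma}[Classical sums]\label{classical}
Let $k\geq2$.
\begin{enumerate}
\item (Hua \cite[Theorem 7.1]{Va}.) If $f\in\Z[x]$ has degree at most $k$, and $q_0$ is the greatest common divisor of $q$ and its non-constant coefficients, then $\E_{x\bmod q}\,e(f(x)/q)\ll(q/q_0)^{-1/k+\eps}$.
\item (Weil; see \cite[Chapter 11]{IK}.) If $z_1,\dots,z_s$ are distinct modulo $p$ and the characters $\chi_i$ modulo $p$ are not all principal, then $|\sum_{x\bmod p}\prod_i\chi_i(x-z_i)|\ll_s\sqrt p$.
\item (Harman \cite[Theorem 1]{Har}.) If a real polynomial $f$ of degree $k$ has leading coefficient within $q^{-2}$ of a reduced fraction $a/q$, then
\[
\sum_{n\leq X}\Lambda(n)e(f(n))\ll X^{1+\eps}(q^{-1}+X^{-1/2}+qX^{-k})^{4^{1-k}}.
\]
\item (Bourgain--Demeter--Guth \cite{BDG}.) For $s=k(k+1)/2$, the system $\sum_{i\leq s}(x_i^j-y_i^j)=0$ $(1\leq j\leq k)$ has $O(H^{s+\eps})$ solutions in $[H]^{2s}$.
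\end{enumerate}
\end{lemma}

We turn to reflection positivity. Put
\[
C=\Z/80\Z,\qquad V=C^n,\qquad D=|V|,
\]
where $n$ is an absolute constant fixed in Section 5. A coordinate $j\in[n]$ and an element $i\in C$ determine a \emph{cut} of $V$. Its halves are $V_+=\{a:a_j\in\{i+1,\dots,i+40\}\}$ and the complement of $V_+$. They are exchanged by the reflection $\iota$ which replaces $a_j$ by $2i+1-a_j$.

Let $\Omega$ be a product of finite abelian groups. Functions on $\Omega$ will depend on finitely many coordinates. A \emph{law} is a probability measure on labellings $z=(z_a)\in\Omega^V$ which is invariant under simultaneous translation of the labels. Each label is then uniformly distributed. A law is \emph{reflection positive} if, for every cut, it is invariant under $z\mapsto z\circ\iota$ and
\[
\E\,G(z|_{V_+})\,G(z\circ\iota|_{V_+})\geq0\qquad\text{for all real }G.
\]
Products of such laws are reflection positive, since tensor products of positive semidefinite matrices are positive semidefinite. For a reflection positive law $\lambda$ and real functions on $\Omega$, put
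\[
\cL((F_a)_{a\in V})=\int\prod_aF_a(z_a)\rd\lambda,\qquad\Phi(F)=\cL(F,\dots,F)^{1/D}.
\]
The next lemma is the chessboard estimate of \cite{FILS}, together with a form of uniform convexity as in \cite{Hat}.

\begin{lemma}[Chessboard estimate]\label{chess}
We have $|\cL((F_a))|\leq\prod_a\Phi(F_a)$. The function $\Phi$ is a translation-invariant seminorm, and $|\int F|\leq\Phi(F)\leq\|F\|_D$. If $X$ is a random function taking finitely many values, all with $\Phi(X)\leq1$, then
\begin{equation}\label{convex}
\Phi(\E X)^D+2^{-D}\,\E\,\Phi(X-\E X)^D\leq1 .
\end{equation}
\end{lemma}

\begin{proof}
For the first claim we may rescale so that all $\Phi(F_a)\leq1$. Maximise $|\cL|$ over all assignments of these functions to the vertices. By Cauchy--Schwarz, a maximiser remains one if either half of a cut is overwritten by the reflection of the other half. Such an operation doubles an arc, in one coordinate, along which the assignment is constant. Treating the coordinates in turn, we reach a constant maximiser. Hence the maximum is at most $1$.

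Multilinear expansion now gives the triangle inequality. The bounds for $\Phi(F)$ follow from $\int F=\cL(F,1,\dots,1)$ and H\"older's inequality. Expansion also gives $\Phi(F+G)^D+\Phi(F-G)^D\leq2^D$ when $\Phi(F),\Phi(G)\leq1$. Apply this to two independent copies of $X$, and use Jensen's inequality, to obtain \eqref{convex}.
\end{proof}

Across each cut, $\cL((F_a))$ is the semi-inner product of two tensors, one formed from each half. By the lemma, the norm of either tensor is at most the product of the $\Phi(F_a)$ over its half.

For a law, the \emph{correlation} between two complementary sets of labels is the least $\tau$ such that
\[
|\E GG'-\E G\,\E G'|\leq\tau\|G\|_2\|G'\|_2
\]
whenever $G$ depends on the first set and $G'$ on the second. It is the norm of a conditional expectation operator on functions of mean zero. Consequently the inequality extends to inner products of Hilbert-valued functions, and the correlation of a product measure is the maximum of the correlations of its factors.

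\section{Exponential sum estimates}

In this section $X=dP$. Fix a smooth $W\geq0$ of compact support, with $W=1$ on $[-1,1]$ and $\sum_{l\in\Z}W(u+2\pi l)=1$. We consider the characters
\[
\xi(n)=\chi(n)(n/X)^{ij}\qquad(\chi\text{ primitive},\ j\in\Z),
\]
and write $|\xi|$ for the maximum of $|j|$ and the conductor of $\chi$. They form the dual group of $\hat\Z^\times\times\mathbb R/2\pi\Z$.

\begin{lemma}[Exact equidistribution]\label{exact}
There is an absolute $c_3>0$ with the following property. If $X$ is large and $1\leq T_0\leq X^{c_3}$, there are coefficients $a_\xi$ $(|\xi|\leq T_0)$ with $\sum|a_\xi|\ll X^\eps$ such that
\[
\Lambda^*(p)=\frac{\log p}{2\pi p}\,W\Bigl(\log\frac pX\Bigr)\sum_{|\xi|\leq T_0}a_\xi\overline{\xi(p)}
\]
satisfies $\sum_p\Lambda^*(p)\xi(p)=1_{\xi=1}$ whenever $|\xi|\leq T_0$.
\end{lemma}

\begin{proof}
Put $T=X^{3c_3}$, take $\nu$ from Lemma \ref{zeros}, and let
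\[
\mathcal M(\xi)=\sum_p\frac{\log p}{2\pi p}W\Bigl(\log\frac pX\Bigr)\xi(p),\qquad\widetilde W(s)=\frac1{2\pi}\int W(u)e^{su}\rd u .
\]
We have $\widetilde W(ij)=1_{j=0}$ for integers $j$. Both $\widetilde W$ and its derivative decay rapidly in vertical strips. For $|\xi|\leq T/2$ the explicit formula gives
\[
\mathcal M(\xi)=1_{\xi=1}-\sum_\rho X^{\rho-1}\widetilde W(\rho-1+ij)+O(X^{-1/3}),
\]
where $\rho$ runs over the non-trivial zeros of $L(s,\chi)$.

Sum the absolute values of $\mathcal M(\xi)-1_{\xi=1}$ over these $O(T^3)$ characters. The error terms and the zeros with $|\Im\rho|>T$ contribute $O(1/T)$. By Lemma \ref{zeros}, if $c_3$ is small, the remaining zeros other than $\beta_1$ contribute
\[
\ll\nu\int_{c_1/\log T}^\infty T^{c_2x}X^{-x}\log X\rd x\ll\nu e^{-c_1/(6c_3)}.
\]
The zero $\beta_1$, if it exists, contributes at most
\[
X^{\beta_1-1}\bigl(1+O(1-\beta_1)\bigr)\leq T^{\beta_1-1}=e^{-\nu}\leq1-\nu/2 .
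\]
For small $c_3$ and large $X$ we conclude that
\[
\sum_{|\xi|\leq T/2}|\mathcal M(\xi)-1_{\xi=1}|\leq1-\nu/4 .
\]
The matrix $(\mathcal M(\xi\overline{\xi'}))$, indexed by $|\xi|,|\xi'|\leq T_0$, therefore has an inverse of norm at most $4/\nu\ll X^\eps$ on $\ell^1$. Apply this inverse to the vector $1_{\xi=1}$.
\end{proof}

Put $g(x)=k(x-1/X)^{k-1}\psi((x-1/X)^k)$ for $x>0$. The following estimate is proved in Appendix A.

\begin{lemma}[Twisted sums]\label{minor}
There are $\eta,\sigma$, which may be chosen as in the last sentence of Theorem \ref{thm2}, with $4\eta\leq c_3$ and the following property. Let $d\leq P^\eta$ and $\xi(n)=\chi(n)n^{ij}$, where $\chi$ has modulus at most $P^{6\eta}$ and $|j|\leq P^{4\eta}$. Then
\[
\sum_{n=dy+1}\Lambda(n)\xi(n)g(n/X)e(\alpha y^k)\ll P^{1+\eps}\bigl(\h(\alpha)^{-1/(2k)}+P^{-\sigma}\bigr).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm2}]
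Apply Lemma \ref{exact} with $T_0=dR^3$. Write $n=dy+1$, $u=\log(n/X)$ and $t=t(u)=(y/P)^k$. For prime $n$ define
\[
\varpi(y)=2\pi\phi(d)\Lambda^*(n)\psi(t)t'(u)=\frac{\phi(d)}X(\log n)\,g(n/X)\sum_\xi a_\xi\overline{\xi(n)} .
\]
Then $S_w(a/q+\beta)=\sum_p\Lambda^*(p)F(p)G(\log(p/X))$, where
\[
F(n)=\phi(d)1_{n\equiv1\,(d)}\,w(y)e(ay^k/q),\qquad G(u)=2\pi\psi(t)t'(u)e(P^k\beta t).
\]
The function $G$ is supported in $[-1,1]$. By the choice of $W$, making it $2\pi$-periodic does not change the sum.

In the range of (1), $F$ has period at most $dR^2$, and $G''\ll R^2$. Truncating the Fourier series of $G$ at $T_0$ changes the sum by $O(X^\eps dR^2/T_0)=O(X^\eps/R)$. After this truncation, Lemma \ref{exact} evaluates the sum exactly as the mean of $F$ on $\hat\Z^\times$ times the mean of $G$. This is the main term in (1).

For (2), note that the units congruent to $1$ modulo $d$ form a subgroup of $(\Z/ds\Z)^\times$ of order at most $s$. On this subgroup, $w(y)$ is a combination of at most $s$ Dirichlet characters modulo $ds$, with $1$-bounded coefficients. Now apply Lemma \ref{minor}, using $\sum|a_\xi|\ll X^\eps$ and $\phi(d)/X\leq1/P$. Proper prime powers contribute negligibly.
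\end{proof}

\section{Restriction for rational frequencies}

Let $f$ be a real function supported on a specified interval of $H$ integers. Its component of denominator $q$ is the function
\[
f_{[q]}(z)=\frac1H\sum_xf(x)c_q(z-x)\qquad(z\in\hat\Z).
\]
Different components are orthogonal. Put $f^{b,s}=sf1_{b+s\Z}$, with the same interval. Since $c_s(x)=\sum_{s'\mid(s,x)}s'\mu(s/s')$, we have
\begin{equation}\label{mobius}
f_{[st]}(z)=\sum_{s'\mid s}\mu(s/s')(f^{z,s'})_{[t]}(z)\qquad\text{when }(s,t)=1 .
\end{equation}

The following lemma is related to the energy estimate of \cite{BM}, the arithmetic level-$d$ inequality of \cite{GS}, and the moment estimate of \cite{O1}. We need its nearly linear dependence on $\Delta$.

\begin{lemma}[Restriction]\label{level}
Let $r\geq2$ be even, $Z\geq1$, $Z^{2r+1}\leq H$ and $0\leq f\leq1$. Suppose that $H^{-1}\sum_xf^{b,s}(x)\leq\Delta$ for all $b$ and all $s\leq Z$. For any such $b,s$, and any set $\mathcal T$ of positive integers $t\leq Z/s$ coprime to $s$,
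\[
\Bigl\|\sum_{t\in\mathcal T}(f^{b,s})_{[t]}\Bigr\|_r\ll_{r,\eps}Z^\eps\Delta^{1-1/r}.
\]
\end{lemma}

\begin{proof}
Let $\cV$ be the largest $L^2$ norm of any of the sums in question. We first show that each such sum $G$ satisfies
\begin{equation}\label{moment}
\|G\|_r\ll Z^\eps\cV .
\end{equation}
For a finite set $J$ of primes, let $G_J$ consist of the terms for which $J$ is the set of prime factors of $t$. This function depends only on $z_J=(z_p)_{p\in J}$ and has mean zero in each of these variables. It vanishes unless $\prod_{p\in J}p\leq Z$. Only $O(Z^\eps)$ integers up to $Z$ have a given set of prime factors. Hence \eqref{mobius} and orthogonality give, uniformly in $J$ and $z_J$,
\begin{equation}\label{square}
\sum_{J'\cap J=\emptyset}\int|G_{J\cup J'}(z_J,z_{J'})|^2\rd z_{J'}\ll Z^\eps\cV^2 .
\end{equation}

The integral $\int G_{J_1}\cdots G_{J_r}$ vanishes if some prime lies in exactly one $J_i$. For $E\subset[r]$ with $|E|\geq2$, let $J_E$ consist of the primes lying in $J_i$ precisely when $i\in E$. Regard $y_E=(J_E,z_{J_E})$ as one variable, to be summed over $J_E$ and integrated over $z_{J_E}$. Then
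\[
\|G\|_r^r\leq\int\prod_{i\leq r}G_i^*\bigl((y_E)_{E\ni i}\bigr),
\]
where $G_i^*=|G_{\bigcup_{E\ni i}J_E}|$ if the sets $J_E$ with $E\ni i$ are disjoint, and $G_i^*=0$ otherwise.

Say that the two largest elements of $E$ own $y_E$. A set $J'$ can be distributed among the variables in $O(Z^\eps)$ ways. So \eqref{square} shows that the $L^2$ norm of $G_i^*$ in the variables owned by $i$ is $O(Z^\eps\cV)$, uniformly in its other variables. Integrate the $y_E$ in increasing order of the second largest element of $E$, each time applying Cauchy--Schwarz to the two owners. When we reach $y_E$, each other $i\in E$ has already had all its own variables integrated, so its factor has been bounded by $O(Z^\eps\cV)$. This proves \eqref{moment}.

Now choose $G$ with $\|G\|_2=\cV$, with corresponding $b,s$. By H\"older's inequality,
\[
\cV^2=\frac sH\sum_{x\equiv b\,(s)}f(x)G(x)\leq\Delta^{1-1/r}\Bigl(\frac sH\sum_{x\equiv b\,(s)}G(x)^r\Bigr)^{1/r},
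\]
where $x$ runs over the given interval. The frequencies of $G^r$ have denominators at most $Z^r$ and coprime to $s$. Its coefficients have $\ell^1$ norm at most $(Z\cV)^r$. Summing geometric series, we bound the bracket by $O(\|G\|_r^r+Z^{2r+1}\cV^r/H)$. Thus $\cV\ll Z^\eps\Delta^{1-1/r}$, and \eqref{moment} completes the proof.
\end{proof}

\section{A Local Inverse Theorem}

Let $\Omega_p=\Z/p\Z$ if $p\nmid2k$, and $\Omega_p=\Z/p^{2k}\Z$ if $p\mid2k$. Put $\Omega=\prod_p\Omega_p$. For a finite set $S$ of primes, write $\Omega_S=\prod_{p\in S}\Omega_p$ and $q_S=\prod_{p\in S}p$. If $x\in\Omega_S$, then $F(x,\cdot)$ denotes the function on $\Omega$ obtained by fixing the coordinates in $S$.

Let $Y_2=\Z_2^\times$, and $Y_p=\{y\in\Z_p:y\not\equiv0,-1\pmod p\}$ for odd $p$. Let $T_p$ be the density of $y^k$ when $y$ is uniform on $Y_p$. By Hensel's lemma, $T_p$ is a function on $\Omega_p$. We distinguish the vertices
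\[
u=(0,\dots,0),\qquad v=(2,\dots,2).
\]

\begin{proposition}[Local inverse theorem]\label{local}
There are absolute constants $n$ and $c_*>0$ such that, for every $k\geq2$, there are laws $\lambda_p,\gamma_p$ on $\Omega_p^V$ with the following properties.
\begin{enumerate}
\item The law $\lambda_p$ is reflection positive. Under $\gamma_p$, the density of $z_v-z_u$ is $O_k(T_p)$ pointwise.
\item For $p\geq p_0(k)$, the non-trivial Fourier coefficients of this density are at most $p^{-1/5}$ in modulus. For these $p$, the correlation under $\lambda_p$ between $z_u$ and the other labels is also at most $p^{-1/5}$.
\item Let $\Phi$ be the seminorm of $\prod_p\lambda_p$, let $\gamma=\prod_p\gamma_p$, and put $\kappa=c_*k^{-5/3}$. Suppose that $\Phi(F_a)\geq1-c_*$ and $\Phi(F_a-F_b)\leq c_*$ for all $a,b\in V$. Then either
\[
\int\prod_aF_a(z_a)\rd\gamma\geq\tfrac12,
\]
or $\Phi(F_a(x,\cdot))>q_S^\kappa$ for some $a$, some finite (possibly empty) $S$ and some $x\in\Omega_S$.
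\end{enumerate}
\end{proposition}

What matters for the application is that $k^2\kappa\to\infty$. In this section implied constants are independent of $k$. We choose, in this order, a large integer $C_0$, then $n=24C_0$, then a large $K_0$, and finally a small $c_*$. Along with the laws we construct a decomposition
\begin{equation}\label{decomp}
\gamma_p=(1-\cE_p)\lambda_p+\cE_p\nu_p+r_p,\qquad0\leq\cE_p\leq1,\qquad\|r_p\|\leq p^{-5/4}1_{p>K_0}.
\end{equation}
Here $\nu_p$ and $r_p$ are signed measures, and the norm is total variation.

For $p\nmid2k$ put $g_p=(k,p-1)$. Then
\begin{equation}\label{Tp}
T_p=\frac p{p-2}\Bigl(\sum_{\chi^{g_p}=1}\chi-1_{\{(-1)^k\}}\Bigr).
\end{equation}
By the evaluation of Gauss sums, its non-trivial Fourier coefficients are at most $\rho_p=\min(1,4g_p/\sqrt p)$ in modulus. For $p\mid2k$ put $\rho_p=1$.

For $x\in C$, let $x^+=x+2$ if $x$ is even and $x^+=x-2$ if $x$ is odd. This map commutes with every reflection. We apply it to $V$ coordinatewise, so that $v=u^+$. For a map $\omega$ of the vertex set to itself, $\omega^*\mu$ denotes the image of a measure $\mu$ under $z\mapsto z\circ\omega$.

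\begin{lemma}[Folding]\label{fold}
There are a random map $C\to C$ and an absolute $c_0>0$ with the following property. Let $0<\beta\leq1$. Let $\mu$ be a law on labellings of $C^{n'}$ which is invariant under reflections and has correlation at most $c_0\beta$ across every cut. Form $I\subset[n']$ by selecting coordinates independently with probability $\beta$. Let $\omega$ act by independent copies of the random map in the coordinates in $I$, and as the identity in the others. Then $\E\,\omega^*\mu$ is reflection positive.
\end{lemma}

\begin{proof}
In the group algebra of the free group on generators $x_a$ $(a\in C)$, put $b_a=x_a+x_a^{-1}$. Give a map $\omega_0:C\to C$ probability proportional to the coefficient of the identity in $b_{\omega_0(1)}\cdots b_{\omega_0(80)}$. These probabilities are invariant under rotating or reflecting the argument of $\omega_0$. Across a cut they form a positive multiple of the Gram matrix of the words $b_{a_1}\cdots b_{a_{40}}$. These words are linearly independent, since $x_{a_1}\cdots x_{a_{40}}$ occurs in just one of them. Let $c_0>0$ be the least eigenvalue of this matrix of probabilities.

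Fix a cut in coordinate $j$, and condition on $\omega$ in the other coordinates. Applying that part of $\omega$ gives a law $\mu'$ which is invariant under $\iota$ and has correlation at most $c_0\beta$ across the cut. If $j\notin I$, the quadratic form of a function $G$ of one half is at least $-c_0\beta\int G^2\rd\mu'$. If $j\in I$, its average over the $j$th map is at least $c_0\int G^2\rd\mu'$. To see this, apply the eigenvalue bound for fixed $z$, and keep only the term in which the half of $C$ is mapped identically. The two cases have probabilities $1-\beta$ and $\beta$, so the total is non-negative. Invariance holds in both cases.
\end{proof}

\subsection{Large primes}

Here $p>\max(K_0,k^{C_0})$. For $n'\geq5$, define a directed graph on $C^{n'}$ by declaring $a\to b$ if $b_j=a_j^+$ for at least $n'-2$ coordinates $j$. It is invariant under reflections and has no loops or opposite edges. For a set $U$ of vertices, let
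\[
\Theta_U(z)=1_{z\text{ is injective on }U}\prod_{a,b\in U,\ a\to b}T_p(z_b-z_a).
\]
Let $\mu$ be the law with density proportional to $\Theta_{C^{n'}}$. In this subsection $\tau$ stands for quantities of size at most $k^{O_{n'}(1)}p^{-1/2}$, and $p$ exceeds a sufficiently large power $k^{C(n')}$.

Integrate out one label at a time, using \eqref{Tp} and Lemma \ref{classical}(2). This shows that $\mu$ is well defined, and that its marginal on any $U$ has density $(1+\tau)\Theta_U$.

Next let $G,G'$ depend on complementary sets $U,U'$. In $\int GG'\rd\mu$, replace the factors joining $U$ to $U'$ by $1$, one pair of vertices at a time. Each such factor is $T_p(\pm(z_b-z_a))$ or $1_{z_a\neq z_b}$, and differs from $1$ by a kernel of operator norm at most $\rho_p$. When all labels other than $z_a,z_b$ are fixed, the remaining factors split into a function of $z_a$ and a function of $z_b$. Since $T_p\leq3k$, each replacement costs at most $\tau\|G\|_{L^2(\mu)}\|G'\|_{L^2(\mu)}$. Thus the correlation between $U$ and $U'$ is at most $\tau$.

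Apply Lemma \ref{fold} with $\beta=k^{O_{n'}(1)}p^{-1/2}$, and put
\[
\lambda_p=\E\,\omega^*\mu,\qquad\gamma_p=\E\bigl(\omega^*\mu\bigm||I|\leq2\bigr),\qquad\cE_p=0 .
\]
Then $\|\gamma_p-\lambda_p\|\ll_{n'}\beta^3$, which gives \eqref{decomp}. If $|I|\leq2$, then $\omega u\to\omega v$. Hence $z_v-z_u$ has density $(1+\tau)T_p$ under $\gamma_p$.

Also $\lambda_p=(1-\beta')\mu+\beta'\mu'$ for a law $\mu'$ and some $\beta'\leq n'\beta$. The label $z_u$ is uniform under both $\mu$ and $\mu'$. By Cauchy--Schwarz, its correlation with the other labels under $\lambda_p$ is at most $\tau+\sqrt{\beta'}\leq p^{-1/5}$.

Fix an integer $C_0\geq\max(3,C(5))$. If $p>k^{C(n)}$, we use the construction with $n'=n$. For the other large primes we use $n'=5$, and let $z_a$ depend only on the first five coordinates of $a$. Across a cut in any further coordinate the two halves then carry identical labels, so reflection positivity persists. This proves (2), and (1) for large primes.

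\subsection{Small primes}

For $j\in[n]$, consider the cut with $V_+=\{a:1\leq a_j\leq40\}$. It separates $u$ from $v$. Call a complex measure $\nu$ \emph{$j$-bounded by $A$} if there are translation-invariant probability measures $m,m'$ on labellings of the two halves such that
\[
\Bigl|\int GG'\rd\nu\Bigr|\leq A\|G\|_{L^2(m)}\|G'\|_{L^2(m')}
\]
for all functions $G,G'$ of the respective halves. This is a bound for an operator norm. So it multiplies under products of measures and extends to Hilbert-valued functions. It is preserved by $\omega^*$ when $j\notin I$. A positive translation-invariant measure is $j$-bounded by its mass, by Cauchy--Schwarz.

For $p\leq\max(K_0,k^3)$, let $\lambda_p$ be uniform, and let $\gamma_p$ have density $T_p(z_v-z_u)$. Then \eqref{decomp} holds with $\cE_p=\rho_p$, $r_p=0$, and $\nu_p$ of density $1+(T_p(z_v-z_u)-1)/\rho_p$. The measure $\nu_p$ has mass $1$ and is $j$-bounded by $1$ for every $j$.

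\subsection{Medium primes}

It remains to treat $\max(K_0,k^3)<p\leq k^{C_0}$. Here $p^{-1/2}\leq\rho_p\leq4p^{-1/6}$. Thus the convolution of $19$ or more copies of $T_p$ equals $1+O(p\rho_p^{19})=1+O(p^{-2})$ pointwise.

Let $\mu$ be the law with density proportional to $\prod_{a\in V}T_p(z_{a^+}-z_a)$. The edges $a\to a^+$ form disjoint cycles of length $40$, so the normalising factor is $1+O(p^{-2})$. A cut divides each cycle into two paths with $19$ edges, and the crossing edges match up the endpoints of the paths. Let $m,m'$ be the probability measures given by the products of the factors within the two halves. Under either of them, the labels at the endpoints have joint density $1+O(p^{-2})$. The marginals of $\mu$ are $(1+O(p^{-2}))m$ and $(1+O(p^{-2}))m'$.

Integrating out the interior labels of the paths, we may write
\begin{equation}\label{cross}
\int GG'\rd\mu=(1+O(p^{-2}))\langle G_0,\mathcal KG_0'\rangle .
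\end{equation}
Here the first factor is the normalising constant, and $G_0,G_0'$ are functions of uniformly distributed endpoint labels. They satisfy $\int G_0=\int G\rd m$ and $\|G_0\|_2\leq(1+O(p^{-2}))\|G\|_{L^2(m)}$, and likewise for $G_0'$. The operator $\mathcal K$ is the tensor product of the convolutions attached to the crossing edges. It fixes constants, preserves functions of mean zero, and has norm at most $\rho_p$ on them. Therefore $\mu$ has correlation at most $2\rho_p$ across every cut. We put $\lambda_p=\E\,\omega^*\mu$, as in Lemma \ref{fold}, with $\beta=2\rho_p/c_0$.

Suppose that $1\leq|I|\leq12$. If $\omega v=(\omega u)^+$, put $\mu_\omega=\mu$. Otherwise define $\mu_\omega$ by deleting from the density of $\mu$ the factors attached to the edge leaving $\omega u$ and the edge entering $\omega v$, and inserting $T_p(z_{\omega v}-z_{\omega u})$. In either case $T_p(z_v-z_u)>0$ on the support of $\omega^*\mu_\omega$. For complex $t$, let
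\[
\nu_\omega(t)=\omega^*\bigl((1-t)\mu+t\mu_\omega\bigr).
\]
If $j\notin I$, the deleted and inserted edges cross the $j$th cut, and the crossing edges still form a matching of endpoints. So \eqref{cross} holds for $\mu_\omega$, with the same $G_0,G_0'$ and with an operator $\mathcal K'$ having the same three properties. In particular $\mu_\omega$ has mass $1+O(p^{-2})$. The operator $(1-t)\mathcal K+t\mathcal K'$ has norm $1$ when $|t|\leq1/(3\rho_p)$. It follows that
\begin{equation}\label{two}
\nu_\omega(t)\text{ is $j$-bounded by }1+O(p^{-2})\quad\text{if}\quad
\begin{cases}j\notin I\text{ and }|t|\leq1/(3\rho_p),\text{ or}\\ j\in I\text{ and }0\leq t\leq1 .\end{cases}
\end{equation}
In the second case we have used only that the measure is positive.

Put
\[
b_p=\log\frac1{3\rho_p},\qquad t_p=\cosh^2\Bigl(\frac{b_p}2\Bigl(1-\frac{24}n\Bigr)\Bigr)\gg\rho_p^{-1+24/n}.
\]
Let $\pi_p\ll\rho_p$ be the probability that $1\leq|I|\leq12$, and let $\nu_p$ be the expectation of $\nu_\omega(t_p)$ conditional on this event. Its mass is $1+O(p^{-3/2})$. Define $\cE_p$ by
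\[
\frac{\cE_p}{1-\cE_p}=\frac{\pi_p}{t_p-1},\qquad\text{so that}\qquad\cE_p\ll\rho_p^{2-24/n}\leq k^{1/2}\rho_p^2 .
\]
We have the identity
\[
\omega^*\mu+\frac{\nu_\omega(t_p)}{t_p-1}=\frac{t_p}{t_p-1}\,\omega^*\mu_\omega .
\]
Hence $(1-\cE_p)\lambda_p+\cE_p\nu_p$ is a positive measure of mass $1+O(p^{-3/2})$. Apart from the terms with $|I|>12$, which have mass $O(\rho_p^{13})=O(p^{-2})$, it is supported where $T_p(z_v-z_u)>0$. Remove those terms and normalise to obtain $\gamma_p$. Then \eqref{decomp} holds. So does (1), since there are only finitely many medium primes for each $k$.

\subsection{Proof of Proposition \ref{local}(3)}

Write $p=1+g_pl$, and sum over the divisors $g_p$ of $k$ and over $l$. The small and medium primes give
\begin{equation}\label{budget}
\sum_p\cE_p\log p\ll_{K_0}\log k\sum_{g\mid k}\Bigl(\sum_{l\leq k^3/g}\sqrt{\frac gl}+k^{1/2}\sum_{l\leq k^{C_0}}\frac gl\Bigr)\ll k^{5/3}.
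\end{equation}

Let $\cL$ be the form attached to $\prod_p\lambda_p$. For a map $X$ from $\Omega_S$ to real functions on $\Omega$, put $\|X\|=(\E_x\Phi(X(x))^D)^{1/D}$. A subscript $S$ on a measure denotes the product over $p\in S$. We claim that, if $S$ consists of small and medium primes, then
\begin{equation}\label{key}
\Bigl|\int\cL\bigl((X_a(z_a))_a\bigr)\rd\nu_S(z)\Bigr|\leq2\prod_a\|X_a\| .
\end{equation}
This inequality holds for any measure which is $j$-bounded by $2$ for some $j$. Indeed, we write $\cL$ as an inner product of two tensors and apply H\"older's inequality on each half. The difficulty is that the cuts available in \eqref{two} depend on the prime.

By averaging, it suffices to fix $I_p$ and $\omega_p$ for each medium $p\in S$, and to replace $\nu_p$ by $\nu_{\omega_p}(t_p)$. Divide the unit circle into $n$ equal arcs, indexed by $[n]$. Choose a smooth function from the circle to $[0,1]$ which vanishes on the arcs indexed by $I_p$ and has mean $1-24/n$. It is the real part of a function $H_p$ which is continuous on the closed disc and holomorphic inside, with $H_p(0)=1-24/n$. Put
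\[
t_p(\zeta)=\cosh^2(b_pH_p(\zeta)/2).
\]
Then $t_p(0)=t_p$ and $|t_p(\zeta)|\leq1/(3\rho_p)$. On the arcs indexed by $I_p$ the function $H_p$ is purely imaginary, so $0\leq t_p(\zeta)\leq1$ there.

Replace each $t_p$ by $t_p(\zeta)$. For $\zeta$ on the $j$th arc, \eqref{two} shows that the product measure is $j$-bounded by $\prod_{p>K_0}(1+O(p^{-2}))\leq2$. The integral in \eqref{key} is holomorphic in $\zeta$, so the maximum principle proves the claim.

Now suppose that the second alternative in (3) fails. For the rest of this section, $o(1)$ denotes a quantity which can be made as small as we please, uniformly in $k$, by taking $K_0$ large and then $c_*$ small. We need only consider the finitely many primes on which the $F_a$ depend. Let $S$ contain each of them independently with probability $\cE_p$. By \eqref{budget},
\begin{equation}\label{typical}
\E\,q_S^{\kappa D}=\prod_p\bigl(1+\cE_p(p^{\kappa D}-1)\bigr)=1+o(1).
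\end{equation}
Expand $\gamma$ using \eqref{decomp}. In a term containing some $r_p$, fix the labels at all such primes and apply \eqref{key}. These terms contribute at most
\[
2\,\E\,q_S^{\kappa D}\Bigl(\prod_{p>K_0}(1+p^{\kappa D-5/4})-1\Bigr)=o(1).
\]
With $X_a(x)=F_a(x,\cdot)$, we obtain
\begin{equation}\label{expand}
\int\prod_aF_a(z_a)\rd\gamma=\E_S\int\cL\bigl((X_a(z_a))_a\bigr)\rd\nu_S+o(1).
\end{equation}
The inner integral is at most $2q_S^{\kappa D}$ in modulus, and $q_S\geq1$. By \eqref{typical} and Markov's inequality, it suffices to show that this integral is $1+o(1)$ when $q_S^{\kappa D}=1+o(1)$.

Fix such an $S$ and a vertex $a$, and put $X=q_S^{-\kappa}X_a$. Then $\Phi(X(x))\leq1$ for all $x$, while
\begin{equation}\label{almost}
\int\cL\bigl((X(z_b))_b\bigr)\rd\lambda_S=q_S^{-\kappa D}\Phi(F_a)^D\geq1-o(1).
\end{equation}
We show that $X$ is nearly constant.

For $p\in S$ we may write $\lambda_p=(1-\beta_p)\mu_p+\beta_p\mu_p'$. Here $\beta_p\leq1/2$, both $\mu_p$ and $\mu_p'$ are laws, and $\mu_p$ has correlation at most $\tau=8K_0^{-1/6}$ across every cut. Let $S'$ be the random set of primes at which $\mu_p'$ is selected, and fix the labels at these primes. The product of the other $\mu_p$ has correlation at most $\tau$ across every cut. Replacing it by the product of its marginals on the two halves of a cut changes the integral by at most $\tau$, and preserves this correlation bound. After doing this for every cut, the labels are independent and uniform.

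Write $X_{S'}$ for the conditional expectation of $X$ given the coordinates in $S'$. Lemma \ref{chess} and H\"older's inequality now bound the left side of \eqref{almost} by $\E_{S'}\|X_{S'}\|^D+O(\tau)$. Since $\|X_{S'}\|$ increases with $S'$, we also have $\E\|X_{S'}\|^D\geq1-o(1)$ for a uniformly random subset $S'$ of $S$. Hence there is a partition $S=S'\cup S''$ for which both $\|X_{S'}\|$ and $\|X_{S''}\|$ are $1-o(1)$. By \eqref{convex}, applied conditionally, both $\|X-X_{S'}\|$ and $\|X-X_{S''}\|$ are $o(1)$. As $(X_{S''})_{S'}=\E X$, it follows that $\|X-\E X\|=o(1)$.

We have shown that $\|X_a-\E X_a\|=o(1)$ for every $a$. Also $\Phi(\E X_a)=1+o(1)$. Moreover $\Phi(\E X_a-\E X_u)\leq c_*$, because $\E X_a-\E X_u$ is an average of translates of $F_a-F_u$. By \eqref{key}, replacing every $X_a$ by the constant $\E X_u$ changes the inner integral in \eqref{expand} by $o(1)$. What remains is $\Phi(\E X_u)^D$ times the mass of $\nu_S$, and this is $1+o(1)$. \qed

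\section{Density Increment}

Take $\eta,\sigma$ from Theorem \ref{thm2}. Decreasing $\sigma$ if $k<100$, we may assume that $\sigma\leq1/(100k)$. Put $B=2k/\eta$, and let $\theta>0$ satisfy
\begin{equation}\label{theta}
\theta<\sigma/k,\qquad\kappa_0:=(B+k)\theta\leq c\kappa,
\end{equation}
where $c>0$ is a sufficiently small absolute constant. Finally, let $\delta>0$ be sufficiently small in terms of all these parameters.

For even $d$, call a set \emph{$d$-free} if it has no difference $y^k$ with $dy+1$ prime. If $\A$ is $d$-free, then $\{x:b+q^kx\in\A\}$ is $dq$-free.

Let $d_p$ be the largest divisor of $d$ coprime to $p$. Multiply all labels in $\lambda_p$ and $\gamma_p$ by $d_p^{-k}$, and denote the resulting seminorm and product law by $\Phi_d$ and $\gamma^{(d)}$. Proposition \ref{local} holds for them, with $T_p$ replaced by the density $T_{p,d}$ of $y^k$ for $y$ uniform on $d_p^{-1}Y_p$. On this last set $dy+1$ is a unit. If $G$ does not depend on the coordinates at primes dividing $q$, then
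\begin{equation}\label{covariant}
\Phi_{dq}\bigl(G(b+q^k\,\cdot\,)\bigr)=\Phi_d(G).
\end{equation}

Call a positive integer \emph{admissible} if it divides some $|\Omega_S|$. In the notation of Section 4, let $L_Zf$ be the sum of the $f_{[q]}$ over admissible $q\leq Z$. This is a real function on $\Omega$. For the indicator $f$ of a subset of an interval of $N$ integers, put
\[
\Psi(f,N,d)=\Phi_d(L_{N^\delta}f).
\]
This quantity is invariant under translation. It is at least the density $N^{-1}\sum f$, and at most $N^{2\delta}$.

\begin{lemma}[Increment]\label{increment}
Let $N$ be large and let $d\leq N^{2/B}$ be even. Let $f$ be the indicator of a $d$-free subset of $[N]$, with $M=\Psi(f,N,d)\geq N^{-\theta}$. Then there are $q\geq1$, $N'\leq N$ and a $dq$-free subset of $[N']$ whose indicator $f'$ satisfies
\[
\Psi(f',N',dq)>M(Nq^B/N')^\theta .
\]
\end{lemma}

\begin{proof}
Suppose not. In this proof $o(1)$ refers to $N\to\infty$. Put
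\[
Q=N^\delta,\qquad Q_1=Q^{41D},\qquad R=Q^{50kD}.
\]

\emph{Step 1: moments and truncation.}
Let $Q\leq Z\leq N^{1/(8k)}$. Let $h$ be the restriction of $f$ to an interval of $H$ integers, where $N/(8Z)\leq H\leq N$. A class modulo $s\leq Z$ splits into classes modulo $s^k$, each of which yields a $ds$-free set. Our assumption therefore allows us to take $\Delta\asymp MZ^{2\kappa_0}$ in Lemma \ref{level}. Use the largest even $r$ with $Z^{4r}\leq N$. Then $r\leq1/\delta$ and $\Delta^{-1/r}\ll N^{\theta/r}\leq Z^{8\theta}$. Hence, for $b,s,\mathcal T$ as in that lemma,
\begin{equation}\label{spread}
\Bigl\|\sum_{t\in\mathcal T}(h^{b,s})_{[t]}\Bigr\|_2\ll MZ^{3\kappa_0}.
\end{equation}
If $Z\leq Q_1$, the same bound holds in $L^{2D}$.

If all frequencies of a function $G$ on $\Omega$ have denominator greater than $Z$, then
\begin{equation}\label{decay}
\Phi_d(G)\ll Z^{-1/(5D)}\|G\|_{2D}.
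\end{equation}
Indeed, by Proposition \ref{local}(2) and orthogonality, the conditional expectation of $G(z_u)$ given the other labels has $L^2$ norm $O(Z^{-1/5}\|G\|_2)$. Now apply H\"older's inequality to the other $D-1$ factors.

\emph{Step 2: a lower bound.}
Put $N_1=\lceil N/3\rceil$. For $i=1,2,3$, let $f_i$ be the restriction of $f$ to $((i-1)N_1,iN_1]$. Define
\[
F_u=L_{Q_1}f_1,\qquad F_v=L_{Q_1}f_3,\qquad F_a=L_Qf\quad(a\neq u,v).
\]
By \eqref{spread} and \eqref{decay}, the functions $L_Zf_i$ with $Z=N_1^\delta,Q,Q_1$ differ by $o(M)$ in the seminorm $\Phi_d$. Thus $\Phi_d(L_Qf_i)\leq(3^\theta+o(1))M$. The average of the three functions $L_Qf_i$ is $(1+o(1))L_Qf$. Since $\theta$ is small, \eqref{convex} gives $\Phi_d(F_a-L_Qf)\leq c_*M/2$ for all $a$.

We claim that, for all $a$, $S$ and $x\in\Omega_S$,
\begin{equation}\label{fibres}
\Phi_d(F_a(x,\cdot))\leq4^\theta Mq_S^\kappa .
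\end{equation}
Write $F_a=L_Zh$, where the interval of $h$ has length $H\geq N/3$, and put $m=|\Omega_S|\ll q_S$. By \eqref{mobius},
\[
F_a(x,\cdot)=\sum_{s\mid m}\sum_{s'\mid s}\mu(s/s')\sum_{t\leq Z/s}(h^{x,s'})_{[t]},
\]
where $t$ is admissible and coprime to $m$. By \eqref{spread}, this function has $L^{2D}$ norm $O(q_S^\eps Q_1^{3\kappa_0}M)$. In view of \eqref{theta}, this proves \eqref{fibres} when $q_S>Q^{1/2}$.

If $q_S\leq Q^{1/2}$, put $q=q_S^2$ and $N'=\lceil H/q^k\rceil$, so that $m\mid q^k$. With the same restrictions on $t$, let
\[
G=\sum_{t\leq N'^\delta}(h^{x,m})_{[t]}.
\]
The components of $G$ and $F_a(x,\cdot)$ agree for $t\leq\min(Z/m,N'^\delta)$, and this minimum is $\gg Q^{1/2}$. So \eqref{spread} and \eqref{decay} give $\Phi_d(F_a(x,\cdot)-G)=o(M)$.

The function $G$ is the average of the sums $\sum_t(h^{b,q^k})_{[t]}$ over the classes $b$ modulo $q^k$ lying above $x$. Put $f'(y)=h(b+q^ky)$. After the substitution $z\mapsto b+q^kz$, the sum belonging to $b$ becomes $q^kN'/H=1+o(1)$ times the average of $L_{N'^\delta}f'$ over the coordinates in $S$. By \eqref{covariant} and our assumption, $\Phi_d(G)\leq(3^\theta+o(1))Mq_S^{2\kappa_0}$. This proves \eqref{fibres}.

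Proposition \ref{local}(3), applied to the functions $F_a/(4^\theta M)$, now gives
\begin{equation}\label{lower}
\int\prod_aF_a(z_a)\rd\gamma^{(d)}\geq M^D/2 .
\end{equation}

\emph{Step 3: reduction to two labels.}
Expand the $F_a$ with $a\neq u,v$ in Fourier series. There are at most $Q^{2D}$ choices of frequencies $(\xi_a)$, and each coefficient is at most $M$ in modulus. To contradict \eqref{lower}, it suffices to prove for each choice that
\begin{equation}\label{goal}
\mathcal I:=\int F_u(z_u)F_v(z_v)\prod_{a\neq u,v}e(\xi_az_a)\rd\gamma^{(d)}\ll Q^{-3D}M^2 .
\end{equation}
Put $\xi=\sum\xi_a$, and let $\ell\leq Q^D$ be the product of the denominators of the $\xi_a$. Multiply the $p$th factor of $\gamma^{(d)}$ by the $p$-part of the character $\prod_ae(\xi_a(z_a-z_u))$. Let $K_p$ be the density of $z_v-z_u$ under this complex measure, regarded as a function on $\Z_p$. Then $K_p\ll T_{p,d}$. For $p\nmid\ell$ it is the probability density described in Proposition \ref{local}.

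For rational $\alpha$, let $\hat K(\alpha)$ be the product of the Fourier coefficients of the $K_p$ at the $p$-parts of $\alpha$. It vanishes unless the denominator $q$ of $\alpha$ is admissible, and it is $O((\ell q)^\eps\ell q^{-1/5})$. Put
\[
A_i(\alpha)=\frac1{N_1}\sum_xf_i(x)e(\alpha x),\qquad\Pi(\alpha)=A_1(\alpha+\xi)A_3(-\alpha).
\]
By translation invariance, $\mathcal I$ is the sum of $\Pi(\alpha)\hat K(\alpha)$ over those $\alpha$ for which both $\alpha$ and $\alpha+\xi$ have denominator at most $Q_1$.

Any other $\alpha$ has denominator greater than $Q_1/\ell\geq Q^{40D}$. For $Q^{40D}\leq Z\leq R$, Cauchy--Schwarz and \eqref{spread} bound the sum of $|\Pi\hat K|$ over denominators in $(Z,2Z]$ by $O(\ell Z^{-1/5+9\kappa_0+\eps}M^2)$. Consequently
\begin{equation}\label{series}
\mathcal I=\sum_{q\leq R}\ \sum_{(a,q)=1}\Pi(a/q)\hat K(a/q)+O(Q^{-3D}M^2).
\end{equation}

\emph{Step 4: the circle method.}
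Define $w_p$ on $d_p^{-1}Y_p$ to be $K_p(y^k)/T_{p,d}(y^k)$, divided by the measure of this set under the $p$th factor of $m_d$. Put $w_p=0$ elsewhere. Then $w_p\ll1$ is a function on $\Omega_p$. Weighting the $p$th factor of $m_d$ by $w_p$ gives $y^k$ the density $K_p$. Let
\[
w=\prod_{p\mid\ell}w_p\sum_{\substack{s\leq R,\ (s,\ell)=1\\ s\text{ squarefree}}}\ \prod_{p\mid s}(w_p-1),\qquad\mathfrak S(a/q)=\int w(y)e(ay^k/q)\rd m_d .
\]
For $p\nmid\ell$ the function $w_p-1$ has mean zero. So only $s\mid q$ contribute to $\mathfrak S(a/q)$, and $\mathfrak S(a/q)=\hat K(a/q)$ when $q\leq R$.

For $p\nmid a$, the unweighted local mean of $e(ay^k/p^j)$ is $O(p^{-j/k+j\eps})$. This follows from Lemma \ref{classical}(1), applied to the complete sum and to the excluded class modulo $p$, as in \cite[Lemma 3.1]{Wang}. Hence $\mathfrak S(a/q)\ll(\ell q)^\eps\ell q^{-1/(5k)}$ for all reduced fractions $a/q$.

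The function $w$ is a sum of at most $R$ functions, each of size $O(N^\eps)$ and period at most $R^2$. Apply Theorem \ref{thm2} with $P=N^{1/k}$ and with $R^{10k}$ in place of $R$; note that $d\leq N^{2/B}=P^\eta$. Using part (1) for $\h(\alpha)\leq R^{10k}$ and part (2) otherwise, we obtain
\begin{equation}\label{pointwise}
S_w(\alpha)\ll N^\eps\bigl(\ell\,\h(\alpha)^{-1/(5k)}+R^3N^{-\sigma/k}\bigr).
\end{equation}
Since the set is $d$-free,
\[
N\int_\T\Pi(\alpha)S_w(\alpha)\rd\alpha=\frac N{N_1^2}\sum_{x,y}f_1(x)e(\xi x)f_3(x+y^k)\varpi(y)w(y)=0 .
\]

Consider first the disjoint arcs $|\alpha-a/q|\leq R/N$ with $q\leq R$. We have $\psi((x'-x)/N)=1$ whenever $f_1(x)f_3(x')\neq0$. Hence Fourier inversion gives
\[
N\int_{\mathbb R}\Pi(a/q+\beta)\hat\psi(N\beta)\rd\beta=\Pi(a/q).
\]
Now use Theorem \ref{thm2}(1), the rapid decay of $\hat\psi$, and the bound $\Pi\ll M^2$. We find that these arcs contribute the sum in \eqref{series}, up to $O(M^2/R)$.

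Outside these arcs $\h(\alpha)>R$. Let $Q\leq Z\leq N^{1/(8k)}$ and $H=\lfloor N/(4Z)\rfloor$. Parseval's identity gives Gallagher's inequality
\[
\int_{|\beta|\leq Z/N}|A_i(a/q+\beta)|^2\rd\beta\ll\frac1{N^2}\sum_x\Bigl|\frac1H\sum_{x<x'\leq x+H}f_i(x')e(ax'/q)\Bigr|^2 .
\]
Sum over the reduced fractions with $q\leq Z$ and use \eqref{spread}. This yields
\[
N\int_{\h(\alpha)\leq Z}|A_i(\alpha)|^2\rd\alpha\ll M^2Z^{6\kappa_0}.
\]
Also $\h(\alpha+\xi)\leq\ell\,\h(\alpha)$. By dyadic decomposition and Cauchy--Schwarz, the first term of \eqref{pointwise} contributes, in the range $R<\h(\alpha)\leq N^{5\sigma}$,
\[
\ll N^\eps\ell R^{-1/(5k)+9\kappa_0}M^2\ll Q^{-3D}M^2 .
\]
Finally $N\int_\T|\Pi|\ll M$ by Parseval's identity. All remaining contributions are therefore
\[
\ll N^\eps R^3N^{-\sigma/k}M\ll Q^{-3D}M^2,
\]
because $M\geq N^{-\theta}$, $\theta<\sigma/k$ and $\delta$ is small. This proves \eqref{goal}, and the lemma follows.
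\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $N_0$. Maximise $\Psi(f,N,d)(N/d^B)^\theta$ over $N\leq N_0$, even $d$, and indicators $f$ of $d$-free subsets of $[N]$. This quantity is at most $N^{2\theta}d^{-B\theta}$, so the maximum exists. If it exceeded a suitable constant, independent of $N_0$, a maximiser would satisfy the hypotheses of Lemma \ref{increment}. That lemma would then produce a larger value. The maximum is therefore bounded, and every $2$-free subset of $[N]$ has size $O(N^{1-\theta})$.

A set $\A$ as in the theorem splits into $2^k$ classes modulo $2^k$, and each class yields a $2$-free set. Thus $|\A|\ll N^{1-\theta}$ for every $\theta$ satisfying \eqref{theta}. For each $k\geq2$ there is such a positive $\theta$.

Now fix a small $\eta$, let $k$ be large, and take $\theta=(1-301\eta)k^{-3}$. Then $\theta<\sigma/k$, and
\[
\kappa_0\leq3\eta^{-1}k^{-2}\leq cc_*k^{-5/3}.
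\]
So \eqref{theta} holds. Letting $\eta$ tend to zero sufficiently slowly with $k$ completes the proof.
\end{proof}

\appendix

\section{Proof of Lemma \ref{minor}}

Write $\alpha=a/q+\beta$ with $(a,q)=1$ and $\h=\h(\alpha)=q(1+P^k|\beta|)$. Note that $\h\ll P^k$. Put $Y=P^{20\eta}$.

We use Heath-Brown's identity \cite{HB} with $\lceil2/\eta\rceil$ factors. It expresses $\Lambda$, in our range, as a bounded combination of convolutions of $1$, $\log$ and M\"obius functions truncated below $Y$. Divide all variables into dyadic ranges. Either some product of their sizes lies in $[Y,Y^2]$, or some variable with coefficient $1$ or $\log$ has size greater than $Y^2$. By partial summation and the divisor bound, it suffices to estimate
\[
\cB=\sum_{\substack{m\asymp M,\ l\asymp L\\ ml=dy+1}}a_mb_l\,g(ml/X)e(\alpha y^k),\qquad ML\asymp X,\quad|a_m|,|b_l|\leq1,
\]
in two cases. In Type II, $Y\leq L\leq Y^2$. In Type I, $L>Y^2$ and $b_l=\xi(l)1_{\mathcal J}(l)$ for an interval $\mathcal J$.

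\subsection*{Small heights}
We show that
\begin{equation}\label{smallheight}
\cB\ll P^{1+\eps}(\h^{-1/(2k)}+P^{-\eta})\qquad\text{if }\h\leq\max(M,L)Y^{-5}.
\end{equation}

First allow arbitrary coefficients, and suppose only that $M,L\gg Y$ and $\h\ll\max(M,L)/Y$. By symmetry take $M\geq L$. By Cauchy--Schwarz,
\[
|\cB|^2\ll M\sum_{l\equiv l'\,(d)}\Bigl|\sum_{ml\equiv1\,(d)}g(ml/X)g(ml'/X)e\bigl(\alpha(y^k-y'^k)\bigr)\Bigr|,
\]
where $ml'=dy'+1$. Write $l-l'=dh$ and $m=m_0+dt$. Then $y=y_0+lt$ and $y'=y_0'+l't$, with $l'y_0-ly_0'=h$. The two leading coefficients of $y^k-y'^k$, as a polynomial in $t$, are
\[
A=l^k-l'^k,\qquad A'=k(y_0l^{k-1}-y_0'l'^{k-1}).
\]
They satisfy $lA'-ky_0A=kl'^{k-1}h$.

For $h\neq0$, split $t$ into classes modulo $q$ and replace the sum in each class by an integral. The total error is $O(\h)$. Lemma \ref{classical}(1) and van der Corput's $k$th derivative test for integrals bound the inner sum by
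\[
\ll\frac Md\,q^{-1/k+\eps}(q,l')(q,h)\Bigl(1+P^k|\beta|\frac{d|h|}L\Bigr)^{-1/k}+\h .
\]
Sum over $l'\asymp L$ and $0<|h|\ll L/d$, and treat $h=0$ trivially. This gives $|\cB|^2\ll P^{2+\eps}(\h^{-1/k}+d/Y)$, as required.

It remains to treat Type I with $M<Y$. Here the assumption in \eqref{smallheight} gives $\h\leq PY^{-4}$. For fixed $m$, the summand is a function of $l$ of period $q_*\leq qP^{7\eta}$, times a function of total variation $O(P^{4\eta}\h/q)$. The period $q_*$ may be taken independent of $m$. Let $r\in[Y,2Y]$ be a prime not dividing $q_*$. The sum over all $l$, and $r$ times the sum over multiples of $r$, both equal the same complete mean times the same integral, up to $O(YP^{11\eta}\h)$. After summation over $m$, this error is $O(P/Y)$.

Now average over these $\gg Y/\log P$ primes $r$. Write $l=rl_1$, and separate the variables in the condition $rl_1\in\mathcal J$ by Perron's formula, at the cost of a logarithm. We obtain bilinear sums in $r\asymp Y$ and $ml_1\asymp X/Y$, with coefficients $O(P^\eps)$. The previous case applies to them. This proves \eqref{smallheight}.

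\subsection*{Arbitrary degree}
The bound \eqref{smallheight} proves the lemma when $\h\leq P^{1/3}$. Suppose that $\h>P^{1/3}$. By Dirichlet's theorem there is a reduced fraction $a'/q'$ with
\[
q'\leq X^kP^{-1/4},\qquad|q'\alpha d^{-k}-a'|\leq P^{1/4}X^{-k}.
\]
Then $P^k\|q'\alpha\|\leq P^{1/4}$, which forces $q'>P^{1/4}$. In the original sum, expand $\chi(n)1_{n\equiv1\,(d)}$ in additive characters, and remove $n^{ij}g(n/X)$ by partial summation. Lemma \ref{classical}(3) bounds the sum by $O(P^{1+12\eta-4^{-k}+\eps})$. This proves the lemma for every $k\geq2$, with $\sigma=\eta$ sufficiently small in terms of $k$.

\subsection*{Large degree}
Now let $\eta$ be fixed and $k$ be large. By \eqref{smallheight}, we may assume that $\h>\max(M,L)Y^{-5}$. Put $H=\lfloor LP^{-\eta/k}/d\rfloor$. Then $H\geq P^\eta$ and $MH\asymp P^{1-\eta/k}$. Replace $l$ by $l+dh$ and average over $h\in[H]$. This gives
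\[
|\cB|\ll P^{1-\eta/k}+\sum_{(m,l)}\bigl|\E_{h\in[H]}\,b_{l+dh}\,e\bigl(\alpha(y+mh)^k\bigr)\bigr|,
\]
where the sum is over $O(P)$ pairs with $m\asymp M$, $l\asymp L$ and $ml=dy+1$. For these pairs $y\asymp P$ and $(m,y)=1$.

At a cost $O(P^{1+\eps-\eta/k})$, we discard the pairs with $(m,q)>P^{\eta/k}$. In Type I we also discard those for which $l$ is outside $\mathcal J$ or within $dH$ of its endpoints. The remaining pairs fall into $O(Y^2)$ classes, in each of which the sequence $(b_{l+dh})_h$ is constant up to $O(P^{-\eta})$. In Type II, a class is specified by $l$. In Type I, it is specified by the residue of $l$ to the modulus of $\chi$, and by an interval of length $LP^{-5\eta}$ containing $l$.

Attach to each pair the point $(\binom kj\alpha y^{k-j}m^j)_{1\leq j\leq k}$ of $\T^k$. Say that two pairs \emph{collide} if their $j$th coordinates differ by at most $H^{-j}$ for all $j$. Let $\mathcal N$ be the largest number of pairs colliding with a given pair, and put $s=k(k+1)/2$. In each class, apply the $k$-dimensional large sieve to the $s$th power of the common sum over $h$. By Lemma \ref{classical}(4), the sum of the $2s$th powers of the averages over $h$ is then
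\[
\ll\mathcal NH^{k(k+1)/2}H^{-2s}H^{s+\eps}\ll\mathcal NP^\eps .
\]
H\"older's inequality gives
\[
\cB\ll P^{1+\eps}\Bigl(P^{-\eta/k}+(Y^2\mathcal N/P)^{1/(k(k+1))}\Bigr).
\]
We shall prove that $\mathcal N\ll Y^{11}$. Since $Y^{13}=P^{260\eta}$, this yields $\sigma=(1-300\eta)k^{-2}$ for large $k$.

Put $j_0=\lceil3/\eta\rceil$. For two colliding pairs write $u_j=y^{k-j}m^j-y'^{k-j}m'^j$, so that $\|k!\,\alpha u_j\|\ll H^{-j}$.

\emph{Case 1: $\h>P^{j_0+3}$.} Suppose that the pairs are distinct. Then $\Delta=my'-m'y$ is non-zero, and
\[
y'u_{j+1}-m'u_j=\Delta y^{k-1-j}m^j .
\]
Put $\gamma=k!\,\alpha\Delta m^{j_0}$ and $k'=k-1-j_0$. It follows that $\|\gamma y^{k'-i}m^i\|\ll PH^{-j_0}\ll P^{-2}$ for $0\leq i\leq k'$.

We use the following observation. If $\|xy\|,\|xm\|\leq t<1/(m+y)$, then $\|x\|\leq t/y$. Indeed, the nearest integers $A,A'$ to $xy,xm$ satisfy $|Am-A'y|<1$, so that $y\mid A$.

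Applying this observation to consecutive monomials lowers $k'$ by one and gains a factor $y$. After $k'$ rounds we have $\|\gamma\|\ll P^{-2}y^{-k'}$. Hence $\h\ll P^{j_0+2}$, a contradiction. So $\mathcal N\leq1$.

\emph{Case 2: $\h\leq P^{j_0+3}$.} Let $j\in\{k-1,k\}$. Then $u_j\ll P^kH^{1-k}$. As $k$ is large, both $|\beta u_j|$ and $H^{-j}$ are $o(1/q)$. A collision therefore implies
\[
q\mid u_k,\qquad q\mid ku_{k-1},\qquad|\beta u_j|\leq H^{-j}\quad(j=k-1,k).
\]
Fix $(m,l)$. The congruence $m'^k\equiv m^k\pmod q$ has $O(q^\eps(m,q)^k)=O(P^{\eta+\eps})$ solutions, as one checks at prime powers. The inequality for $u_k$, together with $m'\asymp M$, confines $m'$ to an interval of length $O(MP^\eta q/\h)$. So there are $O(P^{\eta+\eps}(1+MP^\eta/\h))$ choices of $m'$.

Given $m'$, we have $y'=y_0'+m't$, with $t$ in an interval of length $O(L)$. Since $(m'^k,q)=(m^k,q)\leq P^\eta$, the condition $q\mid ku_{k-1}$ fixes $t$ to a modulus $\gg qP^{-\eta}$. The inequality for $u_{k-1}$ then confines $t$ to an interval of length $O(LP^\eta q/\h)$. This leaves $O(1+LP^{2\eta}/\h)$ choices of $t$.

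Since $M/\h$ and $L/\h$ are less than $Y^5$, we conclude that $\mathcal N\ll P^{4\eta+\eps}Y^{10}\ll Y^{11}$. \qed

\begin{thebibliography}{99}

\bibitem{Baker} R. Baker, \emph{Fractional parts of polynomials over the primes}, arXiv:1606.05779.

\bibitem{BM} T. F. Bloom and J. Maynard, \emph{A new upper bound for sets with no square differences}, Compos. Math. 158 (2022).

\bibitem{Bom} E. Bombieri, \emph{Le grand crible dans la th\'eorie analytique des nombres}, Ast\'erisque 18, second edition, 1987.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016), 633--682.

\bibitem{DR} J. R. Doyle and A. Rice, \emph{The Furstenberg--S\'ark\"ozy theorem for polynomials in one or more prime variables}, arXiv:2405.00868.

\bibitem{FLMMR} S. Fan, A. Lott, \'A. Magyar, M. Matolcsi and I. Z. Ruzsa, \emph{On the van der Corput property for cubes}, arXiv:2611.05267.

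\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon, \emph{Phase transitions and reflection positivity. I}, Comm. Math. Phys. 62 (1978).

\bibitem{Fur} H. Furstenberg, \emph{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Analyse Math. 31 (1977), 204--256.

\bibitem{Gr} B. Green, \emph{On S\'ark\"ozy's theorem for shifted primes}, J. Amer. Math. Soc. 37 (2024).

\bibitem{GS} B. Green and M. Sawhney, \emph{New bounds for the Furstenberg--S\'ark\"ozy theorem}, arXiv:2411.17448.

\bibitem{Har} G. Harman, \emph{Trigonometric sums over primes I}, Mathematika 28 (1981), 249--254.

\bibitem{Hat} H. Hatami, \emph{Graph norms and Sidorenko's conjecture}, Israel J. Math. 175 (2010).

\bibitem{HB} D. R. Heath-Brown, \emph{Prime numbers in short intervals and a generalized Vaughan identity}, Canad. J. Math. 34 (1982), 1365--1377.

\bibitem{Hu} X. Hu, \emph{Improved Weyl bounds on short intervals}, arXiv:2609.02478.

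\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, 2004.

\bibitem{LP} H. Li and H. Pan, \emph{Difference sets and polynomials of prime variables}, arXiv:0709.1758.

\bibitem{O1} OpenAI, \emph{A power saving for square-difference-free sets}, preprint, September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{A power saving for intersective polynomial differences with an exponent depending only on the degree}, preprint, October 2026, github.com/openai/math.

\bibitem{O3} OpenAI, \emph{A power saving for polynomial differences at prime arguments}, preprint, October 2026, github.com/openai/math.

\bibitem{PSS} J. Pintz, W. L. Steiger and E. Szemer\'edi, \emph{On sets of natural numbers whose difference set contains no squares}, J. London Math. Soc. 37 (1988).

\bibitem{Rice} A. Rice, \emph{S\'ark\"ozy's theorem for $\mathcal P$-intersective polynomials}, arXiv:1111.6559.

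\bibitem{Sar} A. S\'ark\"ozy, \emph{On difference sets of sequences of integers, I and III}, Acta Math. Acad. Sci. Hungar. 31 (1978).

\bibitem{TZ} J. Thorner and A. Zaman, \emph{An explicit version of Bombieri's log-free density estimate and S\'ark\"ozy's theorem for shifted primes}, arXiv:2208.11123.

\bibitem{Va} R. C. Vaughan, \emph{The Hardy--Littlewood method}, second edition, Cambridge University Press, 1997.

\bibitem{Wang} M. Wang, \emph{A quantitative bound on Furstenberg--S\'ark\"ozy patterns with shifted prime power common differences in primes}, arXiv:2102.11441.

\end{thebibliography}

\end{document}
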